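\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\ot}{\otimes}
\newcommand{\nnn}{\mathbf n}
\newcommand{\bw}{\mathbf w}
\newcommand{\aaa}{\mathbf a}
\newcommand{\mmm}{\mathbf m}
\newcommand{\ur}{\underline{\mathbf R}}
\newcommand{\Mn}{M_{\langle \nnn\rangle}}
\newcommand{\Mnw}{M_{\langle \nnn,\nnn,\bw\rangle}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tspan}{span}

\begin{document}

\title[Clifford flattenings and matrix multiplication]
{A $2\nnn^2+\nnn-\log_2(\nnn)-8$ lower bound for the border rank of matrix multiplication}
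\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the border rank of the $\nnn\times\nnn$ matrix multiplication tensor $\Mn$
exceeds $2\nnn^2$ for large $\nnn$. More precisely,
$\ur(\Mn)\geq 2\nnn^2+\nnn-\lfloor\log_2(\nnn)\rfloor-8$ for $\nnn\geq 450$.
The new tool is a deformation of Koszul flattenings in which the exterior algebra is replaced by
the Clifford algebra of a quadric through the points of a decomposition.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\BC$. Let $U,V,W$ have dimensions $\nnn,\nnn,\bw$.
Multiplication of an $\nnn\times\nnn$ matrix by an $\nnn\times\bw$ matrix is encoded by the tensor
$$
\Mnw=\sum_{i,j=1}^{\nnn}\sum_{k=1}^{\bw}x_{ij}\ot y_{jk}\ot z_{ki}
\in (U^*\ot V)\ot(V^*\ot W)\ot(W^*\ot U),
$$
abbreviated to $\Mn$ when $\bw=\nnn$.
A tensor $T\in A\ot B\ot C$ has {\it rank} at most $r$ if $T=\sum_{s=1}^r a_s\ot b_s\ot c_s$.
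It has {\it border rank} at most $r$, written $\ur(T)\leq r$, if it lies in the closure of the set of such tensors.
The growth of $\ur(\Mn)$ determines the exponent of matrix multiplication.

Lower bounds for $\ur(\Mn)$ are scarce.
The bound $\frac32\nnn^2$ is due to Strassen \cite{Str}, and Lickteig \cite{Lic} added $\frac\nnn2-1$ to it.
Landsberg and Ottaviani \cite{LO15} obtained $2\nnn^2-\nnn$ with Koszul flattenings.
Landsberg and Micha{\l}ek \cite{LM17,LM18} combined these with the border substitution method and reached
$2\nnn^2-\lceil\log_2(\nnn)\rceil-1$, which has been the record for large $\nnn$ since 2016.
They pointed out in \cite{LM18} that $2\nnn^2$ seemed to be out of reach of all known techniques.
Since then, border apolarity \cite{BB} has given $\ur(M_{\langle 3\rangle})\geq 17$ \cite{CHL},
nonlinear flattenings have given a new proof of $\ur(M_{\langle 2\rangle})=7$ \cite{DM},
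and specially constructed tensors in $\BC^\mmm\ot\BC^\mmm\ot\BC^\mmm$ have been shown to have border rank
above $2\mmm$ \cite{LM25,Lov}. None of this has changed the bound for large matrices.
We prove:

\begin{theorem}\label{main}
Let $h,\ell\geq4$ be integers such that $4\bw\leq h\nnn$ and $9h(2\ell+1)\leq 2\nnn$. Then
$$
\ur(\Mnw)\geq 2\nnn\bw+\nnn-\ell-h+1-\Big\lfloor\frac{4h\bw}{2^{\ell}}\Big\rfloor .
$$
In particular, $\ur(\Mn)>2\nnn^2$ for all $\nnn\geq198$, and for all $\nnn\geq450$,
$$
\ur(\Mn)\geq 2\nnn^2+\nnn-\lfloor\log_2(\nnn)\rfloor-8 .
$$
\end{theorem}

The following table compares the theorem, for $h=4$, with the bound of \cite{LM18}.
$$
\begin{array}{r|r|r|r}
\nnn&\ell&\ur(\Mn)\geq&2\nnn^2-\lceil\log_2(\nnn)\rceil-1\\ \hline
200&5&80{,}092&79{,}991\\
500&12&500{,}484&499{,}990\\
1000&13&2{,}000{,}983&1{,}999{,}989\\
10{,}000&17&200{,}009{,}979&199{,}999{,}985
\end{array}
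$$
The theorem also applies to rectangular products with $\bw$ up to a constant times $\nnn^2/\log\nnn$.
There it replaces the main term $(2\nnn-1)\bw$ of \cite{LO15,LM18} by $2\nnn\bw$.

\medskip

A linear flattening is a linear map from tensors to matrices.
One bounds $\ur(T)$ by dividing the rank of the image of $T$ by the largest rank of the image of a rank one tensor.
Lovitz \cite{Lov} proved that in $\BC^\mmm\ot\BC^\mmm\ot\BC^\mmm$ this never certifies more than $2\mmm-1$.
However, the rank only has to be small on the rank one tensors that appear in a decomposition of $T$,
so the flattening may be allowed to depend on the decomposition.

We use this freedom as follows.
If $r$ is about $2\nnn^2$, the vectors $a_1,\dots,a_r\in\BC^{\nnn^2}$ of a decomposition impose few conditions
on the quadratic forms on $\BC^{\nnn^2}$, which form a space of dimension about $\nnn^4/2$.
If $Q$ vanishes on all the $a_s$, each $a_s$ squares to zero in the Clifford algebra of $Q$,
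just as it does in the exterior algebra.
So the {\it Clifford flattening} defined by $Q$ obeys the same rank bound as the sum of all Koszul flattenings,
which is the case $Q=0$.
What we gain is that non-isotropic vectors are invertible.
Although the decomposition is unknown, the symmetry of $\Mnw$ lets us write down an admissible $Q$,
and its flattening is almost invertible.

The limiting space of quadrics that we use is one graded piece of the ideal studied in border apolarity,
and the idea of making it Borel fixed is taken from \cite{BB,CHL}.
Flattenings coming from vector bundles go back to \cite{LO13},
and the matrix factorization of a quadric by its Clifford algebra is classical, see \cite{BEH}.
The substitution step is that of \cite{LM18}.

We do not improve the leading coefficient $2$, and we show in \S\ref{limits} that our bound for $\Mn$
is within $7$ of the best the method can give.
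Theorem \ref{main} does rule out, for $k\geq 8$, the upper bound
$\ur(M_{\langle 2^k\rangle})\leq 2^{2k+1}$ announced in \cite{Sun}.

\section{Preliminaries}

Let $\aaa=\dim A$ and $G=\GL(A)\times\GL(B)\times\GL(C)$.
We denote by $G(k,A)$ the Grassmannian of $k$-dimensional subspaces of $A$.
For $F\subset A$, the image of $T\in A\ot B\ot C$ in $(A/F)\ot B\ot C$ is denoted $T/F$.

\begin{lemma}\label{fixed}
Let $Y$ be a projective $G$-variety and let $Z\subset(A\ot B\ot C)\times Y$ be closed and $G$-stable.
Assume that the fiber of $Z$ over every tensor of rank at most $r$ is nonempty.
If $\ur(T)\leq r$ and $H\subset G$ is a connected solvable algebraic group fixing $T$,
then the fiber over $T$ contains an $H$-fixed point.
\end{lemma}

\begin{proof}
As $Y$ is projective, the image of $Z$ in $A\ot B\ot C$ is closed, so it contains $T$.
The fiber over $T$ is then a nonempty, closed, $H$-stable subset of $Y$, and Borel's fixed point theorem applies.
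\end{proof}

The first application is border substitution with symmetry.

\begin{proposition}[\cite{BL,LM17,LM18}]\label{subst}
Let $H\subset G$ be a connected solvable algebraic group fixing $T$, and let $0\leq m\leq\min\{\aaa,\ur(T)\}$.
There is an $H$-stable $F\in G(m,A)$ with $\ur(T/F)\leq\ur(T)-m$.
\end{proposition}

\begin{proof}
Put $r=\ur(T)$. The set of pairs $(T',F)$ with $\ur(T'/F)\leq r-m$ is $G$-stable.
It is closed, as one sees by trivializing the quotient bundle locally on $G(m,A)$.
Its fiber over $\sum_{s=1}^ra_s\ot b_s\ot c_s$ contains every $F$ that contains $a_1,\dots,a_m$.
Apply Lemma \ref{fixed}.
\end{proof}

We view $Q\in S^2A^*$ both as a symmetric bilinear form on $A$ and as a quadratic form, so that
$Q(a)=Q(a,a)=\langle Q,a^2\rangle$.
Let $\Lambda A$ be the full exterior algebra, of dimension $2^\aaa$,
and let $\iota_\xi$ denote contraction with $\xi\in A^*$. For $a\in A$ set
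$$
\gamma_Q(a):\Lambda A\to\Lambda A,\qquad \omega\mapsto a\wedge\omega+\iota_{Q(a,\cdot)}\omega .
$$
This is the usual model of left multiplication in the Clifford algebra of $Q$.
It is linear in $a$ and polynomial in $Q$, and
\begin{equation}\label{cliff}
\gamma_Q(a)\gamma_Q(a')+\gamma_Q(a')\gamma_Q(a)=2Q(a,a')\Id .
\end{equation}

\begin{definition}
The {\it Clifford flattening} of $T=\sum_s a_s\ot b_s\ot c_s$ with respect to $Q$ is
$$
T_A^Q:B^*\ot\Lambda A\to\Lambda A\ot C,\qquad
\beta\ot\omega\mapsto\sum_s\beta(b_s)\,\gamma_Q(a_s)\omega\ot c_s .
$$
\end{definition}

Each summand is trilinear in $(a_s,b_s,c_s)$, so $T^Q_A$ depends only on $T$ and $Q$.

\begin{proposition}\label{cliffbound}
Let $\ur(T)\leq r$ and let $H\subset G$ be a connected solvable algebraic group fixing $T$.
There is an $H$-stable subspace $E\subset S^2A$ of dimension at most $r$ such that
\begin{equation}\label{rankbound}
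\rank(T_A^Q)\leq 2^{\aaa-1}r\qquad\text{for all }Q\in E^\perp\subset S^2A^*.
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=G(\min\{r,\dim S^2A\},S^2A)$ and let $Z$ be the set of pairs $(T',E)$ that satisfy \eqref{rankbound}.
The construction is natural, so $Z$ is $G$-stable.
Locally on $Y$ we may choose a basis of $E^\perp$ that depends regularly on $E$.
For each fixed linear combination $Q$ of this basis, the inequality in \eqref{rankbound}
is a closed condition on $(T',E)$. Hence $Z$ is closed.

Let $T'=\sum_{s=1}^ra_s\ot b_s\ot c_s$ and choose $E\in Y$ containing $a_1^2,\dots,a_r^2$.
For $Q\in E^\perp$ we have $Q(a_s)=0$, so $\gamma_Q(a_s)^2=0$ by \eqref{cliff}.
An operator of square zero on $\Lambda A$ has rank at most $2^{\aaa-1}$.
Summing over $s$ gives $(T',E)\in Z$, and Lemma \ref{fixed} applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

The assertions about $\Mn$ are the case $\bw=\nnn$, $h=4$, where the hypothesis reads $\nnn\geq18(2\ell+1)$.
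For $\nnn\geq198$ we may take $\ell=5$, and we get
$\ur(\Mn)\geq2\nnn^2+\lceil\nnn/2\rceil-8$.
For $\ell=\lfloor\log_2(\nnn)\rfloor+4$ the hypothesis is $\nnn\geq36\lfloor\log_2(\nnn)\rfloor+162$,
which holds for all $\nnn\geq450$.
In this case $\lfloor16\nnn/2^\ell\rfloor=1$, which gives the last assertion.

\medskip

We turn to the main inequality. Put
$$
m=\nnn-\ell-h+1,\qquad \nnn'=\nnn-h(2\ell+1).
$$
The hypotheses imply $\nnn\geq162$, $h\leq\frac{2}{81}\nnn$ and
\begin{equation}\label{sizes}
0<m<\nnn,\qquad \nnn'\geq\tfrac79\nnn,\qquad \nnn'-h\geq\tfrac34\nnn,\qquad 2\nnn\bw\leq\tfrac12h\nnn^2 .
\end{equation}
Write $x_{ij}=u^i\ot v_j$.
Let $H\subset\GL(U)\times\GL(V)$ be the Borel subgroup that preserves each
$\tspan\{u^1,\dots,u^i\}$ and each $\tspan\{v_1,\dots,v_j\}$. It fixes $\Mnw$.
The $H$-stable subspaces of $U^*\ot V$ are the spaces $F_\lambda=\tspan\{x_{ij}\mid(i,j)\in\lambda\}$,
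where $\lambda$ is a Young diagram placed in the north-west corner of an $\nnn\times\nnn$ matrix.
Set
$$
A_\lambda=(U^*\ot V)/F_\lambda,\qquad M^\lambda=\Mnw/F_\lambda .
$$
The $x_{ij}$ with $(i,j)\notin\lambda$ form a basis of $A_\lambda$, with dual basis $\xi_{ij}$.
The other $x_{ij}$ are zero in $A_\lambda$. The group $H$ acts on $A_\lambda$ and fixes $M^\lambda$.

The proof has three parts.
In the first we produce a diagram $\lambda$ and a subspace $E\subset S^2A_\lambda$, and we study which monomials occur in $E$.
In the second we write down a quadric $Q\in E^\perp$.
In the third we bound the rank of its Clifford flattening from below.

\bigskip

{\bf Part 1)}
The tensor $\Mnw$ has $\nnn^2$ linearly independent slices in its first factor, so $\ur(\Mnw)\geq\nnn^2>m$.
By Proposition \ref{subst} there is a diagram $\lambda$ with $m$ boxes such that
$$
\ur(\Mnw)\geq m+r,\qquad\text{where } r:=\ur(M^\lambda).
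$$
As $r$ is an integer, it is enough to prove
\begin{equation}\label{goal}
r\geq2\nnn\bw-\frac{4h\bw}{2^\ell}.
\end{equation}
We may therefore assume $r<2\nnn\bw$. From now on $A=A_\lambda$ and $\aaa=\nnn^2-m$. Note that
\begin{equation}\label{outside}
(i,j)\notin\lambda\quad\text{whenever }ij>m .
\end{equation}
Let $E\subset S^2A$ be the $H$-stable subspace given by Proposition \ref{cliffbound} for $M^\lambda$. By \eqref{sizes},
\begin{equation}\label{small}
\dim E<\tfrac12h\nnn^2 .
\end{equation}

We say that a monomial of $S^2A$ {\it occurs} if it has a nonzero coefficient in some element of $E$.
If $x_{ij}x_{kl}$ does not occur, then $\xi_{ij}\xi_{kl}\in E^\perp$.
The space $E$ is the direct sum of its weight spaces for the diagonal torus of $H$.
Hence $\dim E$ is at least the number of distinct weights of monomials that occur.
The weight of $x_{ij}x_{kl}$ is the pair of multisets $(\{i,k\},\{j,l\})$,
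and the only other monomial that can have this weight is $x_{il}x_{kj}$.

\begin{lemma}\label{moves}\
\begin{enumerate}
\item If $ij>m$ and $x_{ij}^2$ occurs, then $\dim E\geq\frac14(ij-m)^2$.
\item Suppose $x_{ij}x_{kl}$ occurs, where $i<k$ and $j\neq l$.
Let $i<c\leq k$, $b\leq j$, $d\leq l$ and $b\neq d$, with $(i,b),(c,d)\notin\lambda$.
Then $x_{ib}x_{cd}$ occurs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) No other monomial has the weight of $x_{ij}^2$, so $x_{ij}^2\in E$.
Apply an element of $H$ with $u^i\mapsto u^1+\dots+u^i$ and $v_j\mapsto v_1+\dots+v_j$.
The result is the square of a sum of at least $ij-m$ distinct basis vectors of $A$.
So at least $\frac12(ij-m)^2$ monomials occur, and at most two of them have any given weight.

(2) The space $E$ contains $x_{ij}x_{kl}+\beta x_{il}x_{kj}$ for some $\beta\in\BC$.
By continuity, $E$ is stable under every pair of flag-preserving endomorphisms of $U^*$ and $V$, invertible or not.
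Apply the pair given by
$$
u^i\mapsto u^i,\qquad u^k\mapsto u^c,\qquad v_j\mapsto v_b,\qquad v_l\mapsto v_d,
$$
with all other basis vectors sent to zero. We get $x_{ib}x_{cd}+\beta x_{id}x_{cb}\in E$.
As $i\neq c$ and $b\neq d$, the second term cannot cancel the first.
\end{proof}

\bigskip

{\bf Part 2)}
If we could make one entry in each row and each column non-isotropic, we would obtain an invertible flattening.
Lemma \ref{moves}(1) allows this away from the first $h$ rows and columns.
For each of these $2h$ lines we use the following configuration instead.

An {\it arrow} is given by distinct rows $i_0,\dots,i_\ell$ and distinct columns $j_0,\dots,j_\ell$.
Its {\it entries} are the positions $(i_t,j_t)$, $(i_0,j_t)$ and $(i_t,j_0)$ for $1\leq t\leq\ell$, and its quadric is
$$
\sum_{t=1}^\ell\big(\xi_{i_tj_t}^2+\xi_{i_0j_t}\xi_{i_tj_0}\big).
$$

Partition the $h(2\ell+1)$ indices $\nnn'+1,\dots,\nnn$ into sets $I_1,\dots,I_h,J_1,\dots,J_h$ of size $\ell$
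and singletons $\{k_1\},\dots,\{k_h\}$, in such a way that
$$
J_1=\{\nnn-\ell+1,\dots,\nnn\}.
$$
We use the following {\it blocks}:
\begin{enumerate}
\item[(a)] for $1\leq i\leq h$, an arrow with $i_0=i$, $j_0=k_i$, $\{i_1,\dots,i_\ell\}=I_i$ and $\{j_1,\dots,j_\ell\}=J_i$;
\item[(b)] the transposes of the arrows in (a);
\item[(c)] for $h<i\leq\nnn'$, the single entry $(i,j)$ with $i+j=\nnn'+h+1$, with quadric $\xi_{ij}^2$.
\end{enumerate}
Every row and every column of the $\nnn\times\nnn$ matrix belongs to exactly one block.
Let $\Sigma$ be the set of entries of all the blocks, and let $Q$ be the sum of their quadrics.

\begin{lemma}\label{admissible}
The set $\Sigma$ is disjoint from $\lambda$, and $Q\in E^\perp$.
\end{lemma}

\begin{proof}
We treat the monomials of $Q$ one at a time.

Consider a square $\xi_{ij}^2$ in $Q$.
Either $i,j>\nnn'$, or $h+1\leq i,j\leq\nnn'$ and $i+j=\nnn'+h+1$. In both cases $ij\geq(h+1)\nnn'$.
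Using \eqref{sizes} and $h\geq4$ we get
$$
ij-m\geq\tfrac{7h-2}{9}\,\nnn\geq\tfrac{13}{18}h\nnn .
$$
In particular $(i,j)\notin\lambda$. If $x_{ij}^2$ occurred, Lemma \ref{moves}(1) would give
$$
\dim E\geq\tfrac{169}{1296}h^2\nnn^2\geq\tfrac{169}{324}h\nnn^2,
$$
contrary to \eqref{small}.

Next consider a product $\xi_{ij}\xi_{kl}$ from an arrow of type (a),
so that $i\leq h$, $j\in J_i$, $k\in I_i$ and $l=k_i$.
Then $j,k,l>\nnn'$ and $j\neq l$, and $(k,l)\notin\lambda$ by \eqref{outside}. We claim that
$$
(i,b)\notin\lambda\quad\text{for }j-h<b\leq j .
$$
If $i=1$, then $b\geq\nnn-\ell-h+2>m$ by the choice of $J_1$.
If $i\geq2$, then $ib\geq2(\nnn'-h)>m$. In both cases the claim follows from \eqref{outside}.

Suppose $x_{ij}x_{kl}$ occurs. By Lemma \ref{moves}(2), so does $x_{ib}x_{cd}$ whenever
$$
j-h<b\leq j,\qquad h<c\leq\nnn',\qquad 1\leq d\leq\nnn'-h,\qquad (c,d)\notin\lambda .
$$
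In this range $d<b$, so distinct triples $(b,c,d)$ give distinct weights. Therefore
$$
\dim E\geq h\big((\nnn'-h)^2-m\big)\geq h\big(\tfrac9{16}\nnn^2-\nnn\big)\geq\tfrac12h\nnn^2,
$$
again contrary to \eqref{small}.

All we used about the Young diagram $\lambda$ is that it has $m$ boxes.
So the same argument, with rows and columns exchanged, applies to the arrows of type (b).
\end{proof}

\bigskip

{\bf Part 3)}
Write $\gamma=\gamma_Q$.
The flattening $(M^\lambda)_A^Q$ sends $y_{jk}^*\ot\omega$ to $\sum_i\gamma(x_{ij})\omega\ot z_{ki}$.
It is thus the direct sum of $\bw$ copies, one for each $k$, of the operator
$$
\Gamma=\big(\gamma(x_{ij})\big)_{1\leq i,j\leq\nnn}:(\Lambda A)^{\oplus\nnn}\to(\Lambda A)^{\oplus\nnn}.
$$
Let $\Gamma_0$ be obtained from $\Gamma$ by replacing the entries outside $\Sigma$ by zero.

Grade $\Lambda A$ by the number of factors $x_{ij}$ with $(i,j)\notin\Sigma$.
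The form $Q$ involves only the coordinates in $\Sigma$.
So $\gamma(x_{ij})$ preserves the degree if $(i,j)\in\Sigma$.
If $(i,j)\notin\Sigma$, it is exterior multiplication by $x_{ij}$ and raises the degree by one.
Hence $\Gamma$ is block triangular for this grading, with diagonal part $\Gamma_0$, and
\begin{equation}\label{triang}
\rank\Gamma\geq\rank\Gamma_0 .
\end{equation}

After permuting its $\nnn$ rows and its $\nnn$ columns, $\Gamma_0$ is the direct sum of the square submatrices given by the blocks of Part 2.
A block of type (c) is invertible, because $\gamma(x_{ij})^2=\Id$. It remains to treat the arrows.

\begin{lemma}\label{arrow}
The submatrix of $\Gamma_0$ given by an arrow has kernel of dimension at most $2^{\aaa-\ell}$.
\end{lemma}

\begin{proof}
Put $p_t=\gamma(x_{i_tj_t})$, $e_t=\gamma(x_{i_0j_t})$ and $f_t=\gamma(x_{i_tj_0})$. The submatrix is
$$
\begin{pmatrix}
0&e_1&\cdots&e_\ell\\
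f_1&p_1&&\\
\vdots&&\ddots&\\
f_\ell&&&p_\ell
\end{pmatrix}.
$$
By \eqref{cliff},
$$
p_t^2=\Id,\qquad e_t^2=f_t^2=0,\qquad e_tf_t+f_te_t=\Id,
$$
and all other pairs of these $3\ell$ operators anticommute.
It follows that the operators $\pi_t=e_tf_t$ are commuting idempotents, and that they commute with $p_1,\dots,p_\ell$.

A vector $(\omega_0,\dots,\omega_\ell)$ lies in the kernel if and only if $\omega_t=-p_tf_t\omega_0$ for all $t\geq1$ and
$D\omega_0=0$, where
$$
D=-\sum_te_tp_tf_t=\sum_tp_t\pi_t .
$$
So the kernel is isomorphic to $\ker D$. As the $p_t$ anticommute,
$$
D^2=\pi_1+\dots+\pi_\ell .
$$
Decompose $\Lambda A$ into the $2^\ell$ joint eigenspaces of $\pi_1,\dots,\pi_\ell$, indexed by $\{0,1\}^\ell$.
Then $\ker D^2$ is the eigenspace indexed by $(0,\dots,0)$.
The involution $e_t+f_t$ commutes with $\pi_{t'}$ for $t'\neq t$, and
$$
(e_t+f_t)\pi_t=f_t=(\Id-\pi_t)(e_t+f_t).
$$
So it exchanges the eigenspaces whose indices differ only in place $t$.
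Hence all the eigenspaces have dimension $2^{\aaa-\ell}$, and $\dim\ker D\leq2^{\aaa-\ell}$.
\end{proof}

There are $2h$ arrows. Combining \eqref{rankbound}, Lemma \ref{admissible}, \eqref{triang} and Lemma \ref{arrow}, we obtain
$$
2^{\aaa-1}r\geq\rank\big((M^\lambda)^Q_A\big)\geq\bw\big(2^\aaa\nnn-2h\cdot2^{\aaa-\ell}\big).
$$
Dividing by $2^{\aaa-1}$ gives \eqref{goal}, and the theorem is proved. \qed

\begin{remark}
In \cite{LO15,LM18} the first factor is projected to a space of dimension $2\nnn-1$, and a single degree of the exterior algebra is used.
A rank one tensor then contributes a fraction $\frac{\nnn}{2\nnn-1}$ of the dimension of that exterior power,
which is the source of the term $-\bw$ in those papers.
Using all degrees brings this fraction down to $\frac12$.
But for $Q=0$ the flattening raises the degree, and the unequal dimensions of consecutive exterior powers force a kernel.
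The contraction term in $\gamma_Q$ removes this obstruction.
\end{remark}

\section{Isotropic rows: the limits of Clifford flattenings}\label{limits}

One may ask whether a different $m$ or a better quadric gives substantially more.
The next proposition shows that the conclusions of Propositions \ref{subst} and \ref{cliffbound},
applied as in Part 1, are consistent with a border rank only $7$ larger than our bound.
In particular, the logarithmic term cannot be removed in this way.

\begin{proposition}\label{limit}
Let $\bw=\nnn$ and $r=2\nnn^2+\nnn-\lfloor\log_2(\nnn)\rfloor-1$.
For every $0\leq m<\nnn^2$ there are a Young diagram $\lambda$ with $m$ boxes and an $H$-stable subspace
$E\subset S^2A_\lambda$ of dimension at most $r-m$ such that, with $\aaa=\nnn^2-m$,
$$
\rank\big((M^\lambda)^Q_{A_\lambda}\big)\leq2^{\aaa-1}(r-m)\qquad\text{for all }Q\in E^\perp .
$$
\end{proposition}

\begin{proof}
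Write $m=(k+1)\nnn-\ell$ with $0\leq k<\nnn$ and $1\leq\ell\leq\nnn$.
Let $\lambda$ consist of the first $k$ rows and the first $\nnn-\ell$ boxes of row $k+1$.
The remaining $\ell$ entries of row $k+1$ span an $H$-stable subspace $L\subset A_\lambda$.
Take $E=S^2L$, so that $\dim E\leq\nnn^2\leq r-m$.

If $Q\in E^\perp$, then $L$ is isotropic, and $\gamma_Q$ makes $\Lambda A_\lambda$ a module over the exterior algebra $\Lambda L$.
This algebra has dimension $2^\ell$, so the module needs at least $2^{\aaa-\ell}$ generators.
By Nakayama's lemma, $\gamma_Q(L)\Lambda A_\lambda$ has codimension at least $2^{\aaa-\ell}$.
This subspace is the image of row $k+1$ of the matrix $\Gamma=(\gamma_Q(x_{ij}))$, and the first $k$ rows of $\Gamma$ are zero.
So $\rank\Gamma\leq2^\aaa(\nnn-k-2^{-\ell})$, and
$$
m+2^{1-\aaa}\rank\big((M^\lambda)^Q_{A_\lambda}\big)\leq2\nnn^2+\nnn-k\nnn-\Big(\ell+\frac{2\nnn}{2^\ell}\Big).
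$$
The inequality $2^y\geq y$ for $y=\log_2(2\nnn)-\ell$ gives $\ell+2\nnn/2^\ell\geq\log_2(\nnn)+1$.
Hence the right hand side is at most $r$.
\end{proof}

\end{document}
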